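\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{openproblem}[theorem]{Open Problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Root}{\mathrm{Root}}
\newcommand{\FPTW}{\mathrm{FPT}\neq\mathrm{W}[1]}

\title{Total Fixed-Parameter Inapproximability of\\ Clique and Biclique from Exact Max-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

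\begin{document}
\maketitle

\begin{abstract}
Chalermsook et al.\ (FOCS'17) showed that Clique and Biclique have no fixed-parameter approximation of any nontrivial ratio, assuming Gap-ETH. The recently announced refutations of ETH remove the premise of their theorem, and also that of the known worst-case proofs of the Parameterized Inapproximability Hypothesis (PIH). Do these conclusions follow from the worst-case hardness of an \emph{exact} problem?

We show that they do. We assume only that for some fixed $d$, Max-$d$-SAT with $n$ variables and arbitrarily many clauses requires time $2^{\Omega(n)}$. This assumption is weaker than ETH and has not been refuted. It holds if Max-Cut or Subset Sum requires exponential time. We derive the following lower bounds for algorithms running in time $f(k)N^{O(1)}$:
\begin{itemize}
\item Clique has no $o(k)$-approximation.
\item 2-CSP on $k$ variables has no $o(k)$-approximation, even on satisfiable instances. This is optimal, yields PIH, and improves on the ratio known under Gap-ETH.
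\item Under the randomized form of the assumption, Balanced Biclique and Induced Matching have no $o(k)$-approximation, and Densest $k$-Subgraph has no $k^{o(1)}$-approximation.
\end{itemize}
Following Bringmann, Cassis, Fischer and K\"unnemann (ICALP'22), we split an exact Max-SAT objective into constantly many contributions and guess their values. Our main technical contribution is an encoding of an assignment into $k$ short shares such that the objective splits over \emph{every} set of $s$ shares, where neither $s$ nor the length of a share grows with $k$.
\end{abstract}

\section{Introduction}

Approximation and parameterization are two standard ways to cope with a hard problem, and Clique resists each of them. It is a long-standing question whether it also resists their combination. Suppose that an $N$-vertex graph has a clique of size $k$. Can we find, in time $f(k)N^{O(1)}$, a clique of size $\log\log k$, or of size $g(k)$ for any unbounded function $g$? If not, Clique is called \emph{totally FPT-inapproximable}. We refer to~\cite{FKLM} for a survey of this area.

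Chalermsook, Cygan, Kortsarz, Laekhanukit, Manurangsi, Nanongkai and Trevisan~\cite{CCK} proved total FPT-inapproximability for Clique, Balanced Biclique and Dominating Set. They assumed Gap-ETH, which already postulates the hardness of an approximation problem. Much subsequent work has sought to replace it by a \emph{gap-free} assumption, such as ETH or $\FPTW$. The published results are as follows.
\begin{itemize}
\item For Dominating Set, $\FPTW$ suffices~\cite{KLM}.
\item For Clique, $\FPTW$ rules out constant ratios~\cite{Lin21} and ratios $k^{o(1)}$~\cite{KK,CFLL}. For Biclique, it rules out exact algorithms~\cite{Lin18}. Total inapproximability under a gap-free worst-case assumption has remained open for both problems, see~\cite{FKLM,KK}.
\item The Parameterized Inapproximability Hypothesis (PIH)~\cite{LRSZ} says that for some $\varepsilon>0$, no FPT algorithm distinguishes satisfiable 2-CSPs on $k$ variables from those in which every assignment violates an $\varepsilon$-fraction of the constraints.\footnote{This is the form used in~\cite{GLRSW}. The original formulation asks for W[1]-hardness, which we do not prove.} Guruswami, Lin, Ren, Sun and Wu~\cite{GLRSW} derived it from ETH; see also~\cite{BKM}. Under Gap-ETH, Dinur and Manurangsi~\cite{DM} ruled out the ratio $k/2^{(\log k)^{1/2+\gamma}}$ for every $\gamma>0$.
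\end{itemize}

\paragraph*{After the Refutation of ETH}
In October 2026, two preprints announced $2^{o(n)}$-time algorithms for 3-SAT~\cite{Claude,OpenAI}; see~\cite{MIT} for an account. They refute ETH, and with it Gap-ETH. Many lower bounds survive with a small loss if one assumes that 3-SAT needs time $2^{n^{1-o(1)}}$~\cite{MIT}. This repair does not work for the results above. Since $f$ is arbitrary, an FPT algorithm only yields an arbitrarily slowly growing saving in the exponent. We therefore need a source problem that may still require truly exponential time, and we have to create the whole gap ourselves.

\paragraph*{Exact Max-SAT as a Source of Gaps}
In their classification of polynomial-time optimization problems, Bringmann, Cassis, Fischer and K\"unnemann~\cite{BCFK} ruled out approximation schemes by a reduction from \emph{exact} Max-3-SAT. They partition the variables into $k$ groups, write the objective as a sum over triples of groups, enumerate the value of every summand, and verify the summands separately. Their reduction needs a sparse formula, and its gap tends to $1$ as $k$ grows. We show that the same plan, applied to a suitable encoding of the assignment, handles dense formulas and gives an unbounded gap.

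\subsection{Our Results}

All our lower bounds rest on the following assumption.

\begin{hypothesis}[Weak Max-SAT]\label{hyp}
There are $d\in\mathbb N$ and $\delta>0$ such that Max-$d$-SAT on $n$ variables and $M$ clauses (repetitions allowed) cannot be solved in time $2^{\delta n}\poly(M)$.
\end{hypothesis}

The \emph{randomized} Weak Max-SAT hypothesis also excludes bounded-error randomized algorithms. In each of the next three theorems, $r$ is fixed \emph{before} $k$.

\begin{theorem}[Clique]\label{thm:clique}
Assume the Weak Max-SAT hypothesis. For every $C$ there is an $r$ such that for every $k\ge r$, no $O(N^C)$-time algorithm distinguishes $N$-vertex graphs that contain $K_k$ from those that do not contain $K_r$. In particular, Clique is totally FPT-inapproximable.
\end{theorem}

\begin{theorem}[2-CSP]\label{thm:csp}
Assume the Weak Max-SAT hypothesis. For every $C$ there is an $r$ such that for every $k>2r$, no $O(N^C)$-time algorithm solves the following problem. Given a 2-CSP with $k$ variables, alphabet size $N$ and a constraint on each of the $\binom k2$ pairs, distinguish whether it is satisfiable or every assignment satisfies fewer than $rk$ constraints. In particular, PIH holds.
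\end{theorem}

In a satisfiable instance, one can satisfy all $k-1$ constraints at one variable in polynomial time. Hence $\Theta(k)$ is the best ratio achievable in FPT time.

\begin{theorem}[Biclique]\label{thm:biclique}
Assume the randomized Weak Max-SAT hypothesis. For every $C$ there is an $r$ such that for every $k\ge 2r$, no randomized $O(N^C)$-time algorithm distinguishes $N$-vertex graphs that contain $K_k$ from those that do not contain $K_{r,r}$ as a subgraph.
\end{theorem}

\begin{corollary}\label{cor:biclique}
Assume the randomized Weak Max-SAT hypothesis. Balanced Biclique and Induced Matching are totally FPT-inapproximable, even on bipartite graphs. Densest $k$-Subgraph has no FPT approximation of ratio $k^{o(1)}$.
\end{corollary}

Table~\ref{tab} compares these results with earlier work.

\begin{table}[ht]
\centering\small
\caption{Ratios ruled out for FPT algorithms under worst-case assumptions. The third column rests on hypotheses whose refutation has been announced.}\label{tab}
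\medskip
\begin{tabular}{|l|l|l|l|}
\hline
Problem & $\FPTW$ & ETH or Gap-ETH & Weak Max-SAT (this work)\\
\hline
Clique & $k^{o(1)}$~\cite{KK} & $o(k)$, Gap-ETH~\cite{CCK} & $o(k)$\\
2-CSP & exact & $O(1)$, ETH~\cite{GLRSW} & $o(k)$\\
 & & $k/2^{(\log k)^{1/2+\gamma}}$, Gap-ETH~\cite{DM} & \\
Balanced Biclique & exact~\cite{Lin18} & $o(k)$, Gap-ETH~\cite{CCK} & $o(k)$, randomized\\
Densest $k$-Subgraph & exact & $k^{o(1)}$, Gap-ETH~\cite{CCK} & $k^{o(1)}$, randomized\\
\hline
\end{tabular}
\end{table}

\paragraph*{On the Strength of the Hypothesis}
ETH implies the Weak Max-SAT hypothesis, so our theorems contain the statements that had been sought under ETH. The refutations of ETH give subexponential algorithms for \emph{sparse} Max-$d$-SAT, but they are not known to extend to dense formulas~\cite{ALPPW,Maj}. The recent hyperclique algorithms~\cite{ALPPW,CIMY,Fischer} solve the dense problem in time $2^{(1-\delta_d)n}$, which is still exponential. If our hypothesis fails, then for every $\delta>0$ both Max-Cut on $n$ vertices and Subset Sum on $n$ numbers of $O(n)$ bits can be solved in time $O(2^{\delta n})$ (Proposition~\ref{prop:weak}). The best bound we know of for Subset Sum is $O(2^{0.49n})$~\cite{OpenAISS}.

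The hypothesis implies $\FPTW$, and we do not know the converse. We do not obtain our results from $\FPTW$ alone.

\subsection{Further Related Work}

\paragraph*{Other Assumptions}
Manurangsi, Rubinstein and Schramm~\cite{MRS} ruled out the ratio $o(k)$ for Densest $k$-Subgraph under the Strongish Planted Clique hypothesis. The same ratio follows for Clique, Biclique and 2-CSP. Their assumption is an average-case statement about a problem that already has a gap. For running-time lower bounds that survive under $\FPTW$, see~\cite{KoKu,KPSXZ}.

\paragraph*{Origins of the Techniques}
Splitting a Max-SAT objective and guessing the parts goes back to Williams~\cite{Wil}. Abboud, Lewi and Williams~\cite{ALW} combined such guessing with sums of squares. Enumerating the advice for an algebraic test is the basis of distributed PCPs~\cite{ARW}. Lin~\cite{Lin21} and Karthik and Khot~\cite{KK} use linear combinations of witness blocks as vertices.

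Our shares resemble packed and multiplicative secret sharing~\cite{FY,CDM}, with shifts in place of field multiplications as in array codes~\cite{BR}. The pairwise check by a symmetric matrix appears in~\cite{Blom,CDM} and underlies Kalai's hyperconnectivity~\cite{Kalai}. To analyze it on sparse graphs we adapt a random-ordering argument of Vill\'anyi~\cite{Vil}. The reduction to Biclique draws on random algebraic graphs~\cite{Bukh} and subspace-evasive sets~\cite{PR}.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$ and $\ip ab=\sum_ta_tb_t$. Logarithms are binary. In a \emph{$k$-colored graph}, every vertex has a color in $[k]$ and adjacent vertices have different colors. A subgraph is \emph{colorful} if its vertices have pairwise different colors.

A maximization problem is \emph{totally FPT-inapproximable} if for no function $f$ and no unbounded function $g$ does an $f(k)N^{O(1)}$-time algorithm find a solution of size at least $g(k)$ whenever the optimum is at least $k$.

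For an integer polynomial $P$ in $n$ variables, let $\|P\|$ be $n$ plus the sum of the absolute values of its coefficients. Our reductions start from the following problem.

\begin{problem}[$\Root_d$]
Given an integer polynomial $P(x_1,\dots,x_n)$ of degree at most $d$, decide whether $P(x)=0$ for some $x\in\{0,1\}^n$.
\end{problem}

Throughout the reductions, $d$, $\varepsilon$ and $k$ are constants. The notation $O(\cdot)$ and $\poly(\cdot)$ may hide any dependence on them, and finite objects that depend only on them are built into the algorithms. When a quantity must be independent of $k$, we say so.

\section{Technical Overview}

We now describe the construction, state the lemmas behind it, and deduce the main theorems. The remaining proofs are in the appendix.

\subsection{The Decomposition of Bringmann et al.}

Partition the variables of a Max-3-SAT instance into $k$ groups. The objective is a polynomial of degree $3$, so it is a sum of $\binom k3$ terms, each depending on three groups. Every term takes polynomially many values, so we can enumerate all combinations of target values~\cite{BCFK}.

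In a NO instance, every assignment misses some target. However, it may miss just one, and dropping a single group then hides the error. We want \emph{every} set of $s$ groups to carry its own decomposition of the whole objective, with $s$ independent of $k$. There would be $s\binom ks$ targets to guess, which is still a constant number.

\subsection{Short Shares}\label{sec:shares}

A natural attempt is to cut the assignment into $T$ blocks and give each group a linear combination of the blocks. For $k$ combinations to be in general position, the scalars need about $\log k$ bits. This cancels the compression when $k$ is much larger than $T$. We use \emph{indeterminates} as scalars instead. Multiplying by an indeterminate only shifts coefficients, so they stay small.

Fix $T\ge2$. Let $Y=\{y_{\alpha,t}:\alpha\in[k],\,t\in[T]\}$ be a set of indeterminates and let $\K=\Q(Y)$. To each color $\alpha$ we associate the column vector
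\[
p_\alpha=(y_{\alpha,1},\dots,y_{\alpha,T})\in\K^T .
\]
Any $T$ of these vectors are linearly independent. Let $\mathcal B$ be the set of monomials in $Y$ of degree less than $T$ in every indeterminate, and let $w=|\mathcal B|$. Put $\mathcal B_\alpha=\bigcup_{t\in[T]}y_{\alpha,t}\mathcal B$. Each of these $T$ shifts has $w/T$ monomials outside $\mathcal B$, so $|\mathcal B_\alpha|\le 2w$.

After adding $O(1)$ dummy variables, we may assume $n=m\cdot wT(T+1)/2$ for an integer $m$. We identify $x\in\Q^n$ with a list of $m$ \emph{symmetric} $T\times T$ matrices $X_1,\dots,X_m$ whose entries are polynomials supported on $\mathcal B$. The coordinates of $x$ are the coefficients of the entries on and above the diagonals.

\begin{definition}[Labels and Shares]
A \emph{label} of color $\alpha$ is a list $u=(u_1,\dots,u_m)$ of vectors in $\K^T$ whose entries are polynomials supported on $\mathcal B_\alpha$ with coefficients in $\{0,\dots,T\}$. The \emph{share} of $x\in\{0,1\}^n$ for color $\alpha$ is the label $(X_1p_\alpha,\dots,X_mp_\alpha)$.
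\end{definition}

Each color has at most $2^\ell$ labels, where
\begin{equation}\label{eq:ell}
\ell:=2wmT\log(T+1)=\frac{4\log(T+1)}{T+1}\cdot n .
\end{equation}
The factor in front of $n$ tends to $0$ as $T$ grows, and it does not depend on $k$.

\begin{definition}[Agreement and Coherence]
Labels $u$ and $v$ of colors $\alpha\ne\beta$ \emph{agree} if $\ip{u_i}{p_\beta}=\ip{v_i}{p_\alpha}$ for all $i\in[m]$. A family $(u_\alpha)_{\alpha\in R}$, with $u_\alpha$ a label of color $\alpha$, is \emph{coherent} if there are matrices $Z_1,\dots,Z_m\in\K^{T\times T}$ with $u_{\alpha,i}=Z_ip_\alpha$ for all $\alpha\in R$ and $i\in[m]$.
\end{definition}

The shares of $x$ are coherent, and they agree pairwise because the $X_i$ are symmetric. Coherence does not require the $Z_i$ to be symmetric or to have polynomial entries.

\subsection{The Gap for Clique and 2-CSP}

We need two properties of this encoding. The first is that a bounded number of agreements per label forces coherence somewhere, however many labels there are.

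\begin{lemma}[Agreement Implies Coherence]\label{lem:rigid}
Let $s\ge T$, let $I\subseteq[k]$ be nonempty, and let $u_\alpha$ be a label of color $\alpha$ for each $\alpha\in I$. If each of these labels agrees with at least $s(T+1)$ of the others, then $(u_\alpha)_{\alpha\in R}$ is coherent for some $R\subseteq I$ of size $s$.
\end{lemma}

The second is that a polynomial of bounded degree splits over any large enough coherent family.

\begin{lemma}[Decomposition]\label{lem:decomp}
Let $D\ge1$ be a constant, let $F$ be an integer polynomial of degree at most $D$ in $n$ variables, and let $R\subseteq[k]$ have size $T^D$. There are a map $\Dec_R$ from coherent families on $R$ to $\Q^n$ and, for each $\alpha\in R$, a function $F_{R,\alpha}$ on the labels of color $\alpha$, such that:
\begin{enumerate}
\item $\Dec_R$ maps the shares of any $x\in\{0,1\}^n$ to $x$.
\item Every coherent family $u=(u_\alpha)_{\alpha\in R}$ satisfies $F(\Dec_R(u))=\sum_{\alpha\in R}F_{R,\alpha}(u_\alpha)$.
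\item $F_{R,\alpha}$ can be evaluated in time $\poly(\|F\|)$. Its values are integer multiples of $1/\Delta$ of absolute value $O(\|F\|)$, for a positive integer constant $\Delta$.
\end{enumerate}
\end{lemma}

Guessing the values of all the $F_{R,\alpha}$ gives our first reduction.

\begin{theorem}[Colorful Gap]\label{thm:colorful}
For all $d$ and $\varepsilon>0$ there is an $r$ such that for every $k\ge r$ the following holds. Given a $\Root_d$ instance $P$, we can compute in time $2^{2\varepsilon n}\poly(\|P\|)$ a list of $\poly(\|P\|)$ many $k$-colored graphs, each on $O(2^{\varepsilon n})$ vertices, such that:
\begin{itemize}
\item \textbf{Completeness:} If $P$ has a root in $\{0,1\}^n$, then some graph contains $K_k$.
\item \textbf{Soundness:} Otherwise, no graph has a nonempty colorful subgraph of minimum degree at least $r$.
\end{itemize}
\end{theorem}

\subsection{The Gap for Biclique}

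These graphs can contain huge bicliques between two color classes. To remove them, we impose random linear equations on the vertices and random bilinear equations on the edges. The shares of an assignment span a space of dimension at most $T$. We can therefore guess the right-hand sides for all $k$ colors at once, at a cost whose exponent is independent of $k$.

The bilinear equations force one side of any biclique into a subspace of bounded dimension over a field of rational functions. The difficulty is that such a subspace may contain a number of labels of one color that grows with $k$. We prove a structure lemma (Lemma~\ref{lem:junta}) that leaves two cases. Either the linear relations among these labels involve boundedly many indeterminates, and then there are few labels. Or some nonzero combination of the labels lies in a small set, and the random linear equations exclude this.

\begin{theorem}[Biclique-Free Gap]\label{thm:free}
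For all $d$ and $\varepsilon>0$ there is an $r'$ such that for every $k\ge r'$ the following holds. Given a $\Root_d$ instance $P$ with $n$ sufficiently large, a randomized algorithm computes in time $2^{4\varepsilon n}\poly(\|P\|)$ a list of $2^{2\varepsilon n}\poly(\|P\|)$ graphs, each on $O(2^{\varepsilon n})$ vertices, such that:
\begin{itemize}
\item \textbf{Completeness:} If $P$ has a root in $\{0,1\}^n$, then some graph contains $K_k$.
\item \textbf{Soundness:} Otherwise, with probability at least $9/10$, no graph contains $K_{r',r'}$.
\end{itemize}
\end{theorem}

\subsection{Proving the Main Theorems}

\begin{proof}[Proof of Theorems~\ref{thm:clique}, \ref{thm:csp} and~\ref{thm:biclique}]
Let $d$ and $\delta$ be as in the hypothesis. The number of violated clauses of a Max-$d$-SAT instance is an integer polynomial $V$ of degree at most $d$. After discarding unused variables, $\|V\|=O(M)$. Solving $\Root_d$ on $V-t$ for $t=0,\dots,M$ solves the instance. Hence $\Root_d$ has no $2^{\delta n}\poly(\|P\|)$-time algorithm. By standard error reduction, the same holds for randomized algorithms under the randomized hypothesis.

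We may assume $C\ge2$. Set $\varepsilon=\delta/(C+2)$, and let $r$ and $r'$ be given by Theorems~\ref{thm:colorful} and~\ref{thm:free}. Suppose that an algorithm as in one of the three theorems exists for some $k$. We run the reduction, apply the algorithm to every output graph (stopping it at its time bound), and accept if some call accepts.
\begin{itemize}
\item \textbf{Clique:} If $P$ has no Boolean root, no graph from Theorem~\ref{thm:colorful} contains $K_{r+1}$, because cliques are colorful. So we obtain Theorem~\ref{thm:clique} with the constant $r+1$.
\item \textbf{2-CSP:} Given a graph from Theorem~\ref{thm:colorful}, take the colors as variables and the vertices as the alphabet. The constraint on $(\alpha,\beta)$ accepts the adjacent pairs of colors $\alpha$ and $\beta$. A $k$-clique is a satisfying assignment. The constraints satisfied by any assignment are the edges of a colorful subgraph. If $P$ has no Boolean root, we can delete all its vertices one by one, each having degree less than $r$ when deleted. So it has fewer than $rk$ edges.
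\item \textbf{Biclique:} Use Theorem~\ref{thm:free} and the constant $r'$. Repeat each call $\poly(\|P\|)$ times and take the majority. Then, with probability at least $9/10$, all calls on promise instances are answered correctly.
\end{itemize}
In each case we decide $\Root_d$ in time $2^{(C+2)\varepsilon n}\poly(\|P\|)=2^{\delta n}\poly(\|P\|)$, a contradiction.

Finally, an $f(k)N^C$-time algorithm runs in time $O(N^C)$ for each fixed $k$. If it finds cliques of unbounded size $g(k)$, choose $k>r$ with $g(k)>r$. If it refutes PIH for the gap $1/2$, choose $k$ with $rk\le\frac12\binom k2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:biclique}]
We use the standard transformations, as in~\cite{CCK}. Let $C\ge2$ be the exponent of the assumed algorithm. Take $r$ from Theorem~\ref{thm:biclique}, and let $G=(V,E)$ be an instance of the problem in that theorem.

For Balanced Biclique, join $(u,1)$ to $(v,2)$ if $uv\in E$. A $K_k$ in $G$ gives a $K_{\lfloor k/2\rfloor,\lfloor k/2\rfloor}$. Conversely, a $K_{r,r}$ in the new graph gives one in $G$.

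For Induced Matching, join $(u,1)$ to $(v,2)$ if $uv\notin E$, including the case $u=v$. A $K_k$ gives an induced matching of size $k$. An induced matching with edges $(u_i,1)(v_i,2)$, $i\in[2r]$, has $u_iv_j\in E$ for all $i\neq j$. So $u_1,\dots,u_r$ and $v_{r+1},\dots,v_{2r}$ form a $K_{r,r}$ in $G$.

For Densest $k$-Subgraph, use the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{KST}: a $K_{r,r}$-free graph on $k$ vertices has at most $c_rk^{2-1/r}$ edges, where $c_r$ depends only on $r$. For large $k$, this is less than $\binom k2/k^{o(1)}$.

In each case, a suitable fixed $k$ contradicts Theorem~\ref{thm:biclique}.
\end{proof}

\section{Discussion and Open Problems}

Total FPT-inapproximability of Clique and Biclique, as well as PIH, follow from the exponential hardness of one exact problem. The only structure we use is that its objective has bounded degree and small coefficients. The adjacency relation of an arbitrary $N$-vertex graph has degree $\Theta(\log N)$ in the bits of the vertex names, so our reduction cannot start from exact Clique.

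\begin{openproblem}
Does $\FPTW$ imply PIH, or the total FPT-inapproximability of Clique?
\end{openproblem}

Two quantitative questions also remain.
\begin{itemize}
\item In Theorems~\ref{thm:clique} and~\ref{thm:csp}, our $r$ is polynomial in $C$. Thus finding an $r$-clique under the promise of a much larger clique takes time $N^{r^{\Omega(1)}}$. Gap-ETH gave $N^{\Omega(r)}$~\cite{CCK}. Does this stronger bound follow if Max-Cut requires exponential time?
\item Can the ratio for Densest $k$-Subgraph be raised to $o(k)$? This would require excluding all small subgraphs of large minimum degree, including those with repeated colors.
\end{itemize}

\appendix
\section*{Appendix}

Appendix~\ref{app:hyp} relates our hypothesis to Max-Cut and Subset Sum. Appendix~\ref{app:shares} proves the two lemmas on shares. Appendix~\ref{app:clique} contains the reduction for Clique and 2-CSP, and Appendix~\ref{app:biclique} contains the reduction for Biclique.

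\section{The Hardness Assumption}\label{app:hyp}

The following reductions are standard. The one for Subset Sum uses the carries and squares of~\cite{ALW}.

\begin{proposition}\label{prop:weak}
Suppose that the Weak Max-SAT hypothesis fails. Then for every $\delta>0$, Max-Cut on $n$ vertices and Subset Sum on $n$ nonnegative integers of $O(n)$ bits can be solved in time $O(2^{\delta n})$.
\end{proposition}

\begin{proof}
Minimizing a quadratic integer polynomial $P$ over $\{0,1\}^n$ reduces to Max-2-SAT with $n$ variables and $O(\|P\|)$ clauses. To see this, apply the identities
\[
x_i^2=x_i,\qquad -x_i=-1+(1-x_i),\qquad -x_ix_j=-1+(1-x_i)+x_i(1-x_j).
\]
They turn $P$ into a constant plus a nonnegative integer combination of products of at most two literals. Each such product is the indicator of a violated clause.

This covers Max-Cut. For Subset Sum, write the items $a_i$ and the target $b$ in base $B=2^{\lceil\log n\rceil}$. Denote their digits by $a_{i,j}$ and $b_j$, for $0\le j<t=O(n/\log n)$. Then $\sum_ia_ix_i=b$ holds if and only if there are carries $c_0,\dots,c_t\in\{0,\dots,B-1\}$ with $c_0=c_t=0$ and
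\[
\sum_{j<t}\Big(\sum_ia_{i,j}x_i+c_j-b_j-Bc_{j+1}\Big)^2=0 .
\]
With the carries written in binary, the left side is a nonnegative quadratic polynomial in $O(n)$ Boolean variables, with coefficients of absolute value $\poly(n)$.
\end{proof}

\section{Properties of the Shares}\label{app:shares}

We use the notation of Section~\ref{sec:shares}.

\subsection{Agreement Implies Coherence}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Join two colors in $I$ if their labels agree. Given an ordering of $I$, call a color \emph{heavy} if it has at least $s$ earlier neighbors, and \emph{light} otherwise. In a uniformly random ordering, the number of earlier neighbors of $\alpha$ is uniform on $\{0,\dots,\deg\alpha\}$. So $\alpha$ is light with probability $s/(\deg\alpha+1)<1/(T+1)$. Fix an ordering with fewer than $|I|/(T+1)$ light colors. It satisfies
\begin{equation}\label{eq:heavy}
\#\text{heavy}>T\cdot\#\text{light}.
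\end{equation}

Let $W_j$ be the $\K$-space of all families $(a_\beta)$ of vectors in $\K^T$, indexed by the first $j$ colors, such that $\ip{a_\beta}{p_\gamma}=\ip{a_\gamma}{p_\beta}$ for every edge $\beta\gamma$ among these colors. In particular, $W_0=0$. Consider the projection $W_j\to W_{j-1}$. Its kernel has dimension at most $T$. If the $j$-th color is heavy, the kernel is zero, since the vectors $p_\beta$ of its earlier neighbors span $\K^T$.

If no heavy color had a surjective projection, then $\dim W_{|I|}\le T\cdot\#\text{light}-\#\text{heavy}$, which is negative by~\eqref{eq:heavy}. So there is a heavy color $\alpha$, say the $j$-th, for which $W_j\to W_{j-1}$ is surjective. Let $R$ be a set of $s$ earlier neighbors of $\alpha$. We claim that for all $a\in W_{j-1}$ and $\lambda\in\K^R$,
\begin{equation}\label{eq:dep}
\sum_{\beta\in R}\lambda_\beta p_\beta=0\quad\Longrightarrow\quad\sum_{\beta\in R}\lambda_\beta a_\beta=0 .
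\end{equation}

Let $\K'=\Q(Y\setminus\{y_{\alpha,1},\dots,y_{\alpha,T}\})$. Both $W_{j-1}$ and the space of all $\lambda$ with $\sum_\beta\lambda_\beta p_\beta=0$ are defined by linear equations over $\K'$. They therefore have bases with entries in $\K'$. By bilinearity, it suffices to prove~\eqref{eq:dep} when $a$ and $\lambda$ have entries in $\K'$. Extend $a$ to an element of $W_j$ by a vector $a_\alpha\in\K^T$. Then
\[
\Big\langle\sum_{\beta\in R}\lambda_\beta a_\beta,\;p_\alpha\Big\rangle=\Big\langle a_\alpha,\;\sum_{\beta\in R}\lambda_\beta p_\beta\Big\rangle=0 .
\]
The vector $\sum_\beta\lambda_\beta a_\beta$ has entries in $\K'$, and the entries of $p_\alpha$ are linearly independent over $\K'$. So this vector is zero, which proves~\eqref{eq:dep}.

For each $i\in[m]$, the vectors $u_{\beta,i}$ of the first $j-1$ colors form an element of $W_{j-1}$. By~\eqref{eq:dep}, the assignment $p_\beta\mapsto u_{\beta,i}$ for $\beta\in R$ extends to a linear map $Z_i\colon\K^T\to\K^T$. Hence $(u_\beta)_{\beta\in R}$ is coherent.
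\end{proof}

\subsection{Decomposing a Polynomial}

Fix $R\subseteq[k]$ of size $T^D$. Let $\mathcal E_\alpha$ be the $\Q$-space of vectors in $\Q[Y]^T$ whose entries are supported on $\mathcal B_\alpha$, and let
\[
\mathcal Z=\{Z\in\K^{T\times T}: Zp_\alpha\in\mathcal E_\alpha\text{ for all }\alpha\in R\}.
\]
Since $|R|\ge T$, the vectors $Zp_\alpha$ determine $Z$. So $\mathcal Z$ is a finite-dimensional $\Q$-space. It does not depend on $n$.

\begin{lemma}\label{lem:forms}
Let $1\le j\le D$. For every $\Q$-multilinear form $\theta\colon\mathcal Z^j\to\Q$ there are $\Q$-multilinear forms $\theta_\alpha\colon\mathcal E_\alpha^j\to\Q$ with
\[
\theta(Z_1,\dots,Z_j)=\sum_{\alpha\in R}\theta_\alpha(Z_1p_\alpha,\dots,Z_jp_\alpha)\qquad\text{for all }Z_1,\dots,Z_j\in\mathcal Z .
\]
\end{lemma}

\begin{proof}
By duality, it suffices to show that the $\Q$-linear map
\[
\sigma\colon\mathcal Z^{\otimes j}\to\bigoplus_{\alpha\in R}\mathcal E_\alpha^{\otimes j},\qquad Z_1\otimes\dots\otimes Z_j\mapsto(Z_1p_\alpha\otimes\dots\otimes Z_jp_\alpha)_{\alpha\in R}
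\]
is injective, where the tensor products are over $\Q$.

Let $Y^{(1)},\dots,Y^{(j)}$ be disjoint copies of $Y$, and let $\K_j=\Q(Y^{(1)},\dots,Y^{(j)})$. A superscript $(h)$ indicates that $Y$ is replaced by $Y^{(h)}$. The map $f_1\otimes\dots\otimes f_j\mapsto f_1^{(1)}\cdots f_j^{(j)}$ embeds $\K^{\otimes j}$ into $\K_j$. This is clear for polynomials, and follows in general by clearing denominators. Hence the Kronecker product $Z_1^{(1)}\otimes\dots\otimes Z_j^{(j)}$ embeds $\mathcal Z^{\otimes j}$ into the $T^j\times T^j$ matrices over $\K_j$.

An element of $\ker\sigma$ becomes a matrix that annihilates the vectors
\[
p_\alpha^{(1)}\otimes\dots\otimes p_\alpha^{(j)}\in\K_j^{T^j}\qquad(\alpha\in R).
\]
Any $T^j$ of these vectors are linearly independent. Indeed, all entries of all the $p_\alpha^{(h)}$ are distinct indeterminates. We can therefore substitute unit vectors for the $p_\alpha^{(h)}$ so that the $T^j$ products become the standard basis, which shows that their determinant is nonzero. Since $|R|\ge T^j$, the matrix is zero.
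\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $\mathcal X\subseteq\mathcal Z$ be the $\Q$-space of symmetric matrices whose entries are polynomials supported on $\mathcal B$. Fix a $\Q$-linear projection $\pi\colon\mathcal Z\to\mathcal X$. A coherent family $u$ on $R$ determines unique matrices $Z_1,\dots,Z_m\in\mathcal Z$. Let $\Dec_R(u)\in\Q^n$ be the vector identified with $(\pi(Z_1),\dots,\pi(Z_m))$. For the shares of $x$ we have $Z_i=X_i\in\mathcal X$, which proves the first item.

Each coordinate of $\Dec_R(u)$ has the form $\xi(\pi(Z_i))$, where $i\in[m]$ and $\xi$ is one of the constantly many coordinate functionals on $\mathcal X$. So a monomial of $F$ of degree $j\ge1$, evaluated at $\Dec_R(u)$, equals
\[
\prod_{h=1}^j\xi_h(\pi(Z_{i_h}))=\theta(Z_{i_1},\dots,Z_{i_j}),
\]
where the multilinear form $\theta$ depends only on $\xi_1,\dots,\xi_j$. The indices $i_h$ need not be distinct. By Lemma~\ref{lem:forms}, this value equals $\sum_{\alpha\in R}\theta_\alpha(u_{\alpha,i_1},\dots,u_{\alpha,i_j})$.

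Define $F_{R,\alpha}$ as the sum of the $\alpha$-terms over all nonconstant monomials of $F$, weighted by their coefficients. Add the constant term of $F$ for one arbitrary $\alpha\in R$. This defines $F_{R,\alpha}$ on all labels of color $\alpha$ and proves the second item.

Only constantly many forms $\theta_\alpha$ occur, and each component of a label ranges over a set of constant size. So the values $\theta_\alpha(u_{\alpha,i_1},\dots,u_{\alpha,i_j})$ come from a finite table of rationals that is independent of $n$ and $F$. Taking $\Delta$ to be their common denominator proves the third item.
\end{proof}

\section{Hardness of Clique and 2-CSP}\label{app:clique}

\begin{proof}[Proof of Theorem~\ref{thm:colorful}]
Choose $T\ge2$ with $4\log(T+1)/(T+1)\le\varepsilon$, and set
\[
D=\max\{2d,4\},\qquad s=T^D,\qquad r=s(T+1).
\]
None of these depends on $k$. Now fix $k\ge r$ and pad $n$ as in Section~\ref{sec:shares}. Let
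\[
F(x)=P(x)^2+\sum_{i=1}^n(x_i^2-x_i)^2 .
\]
This polynomial has degree at most $D$, and $\|F\|=O(\|P\|^2)$. Its roots in $\Q^n$ are exactly the roots of $P$ in $\{0,1\}^n$. Apply Lemma~\ref{lem:decomp} to $F$ and to every $R\subseteq[k]$ of size $s$.

A \emph{target list} $\tau$ assigns to each such $R$ and each $\alpha\in R$ a value $\tau_{R,\alpha}$ in the range given by the third item of that lemma, subject to
\[
\sum_{\alpha\in R}\tau_{R,\alpha}=0\qquad\text{for every }R .
\]
There are $O(\|F\|)^{s\binom ks}=\poly(\|P\|)$ target lists. For each of them we output the following graph $G_\tau$.
\begin{itemize}
\item The vertices of color $\alpha$ are the pairs $(\alpha,u)$, where $u$ is a label of color $\alpha$ with $F_{R,\alpha}(u)=\tau_{R,\alpha}$ for all $R\ni\alpha$.
\item Two vertices of different colors are adjacent if their labels agree.
\end{itemize}
By~\eqref{eq:ell}, $G_\tau$ has at most $k2^\ell=O(2^{\varepsilon n})$ vertices. Testing all labels and all pairs of labels takes time $2^{2\varepsilon n}\poly(\|P\|)$.

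\emph{Completeness.} Let $x\in\{0,1\}^n$ be a root of $P$, with shares $u_1,\dots,u_k$. Put $\tau_{R,\alpha}=F_{R,\alpha}(u_\alpha)$. By Lemma~\ref{lem:decomp}, $\sum_{\alpha\in R}\tau_{R,\alpha}=F(x)=0$ for every $R$. So $\tau$ is a target list, and the shares form a $k$-clique in $G_\tau$.

\emph{Soundness.} Suppose that some $G_\tau$ has a nonempty colorful subgraph of minimum degree at least $r$. By Lemma~\ref{lem:rigid}, its labels include a coherent family $u=(u_\alpha)_{\alpha\in R}$ with $|R|=s$. Then
\[
F(\Dec_R(u))=\sum_{\alpha\in R}F_{R,\alpha}(u_\alpha)=\sum_{\alpha\in R}\tau_{R,\alpha}=0 .
\]
Hence $\Dec_R(u)$ is a root of $P$ in $\{0,1\}^n$.
\end{proof}

\section{Hardness of Biclique}\label{app:biclique}

We first prove the structure lemma, then describe the reduction, and finally analyze it.

\subsection{Polynomial Vectors in a Subspace}

In this subsection, $\F$ is any field and $Y$ is any finite set of indeterminates. Each $y\in Y$ has an integer degree bound $L_y$ with $1\le L_y\le L$. For $A\subseteq Y$, put $L_A=\prod_{y\in A}L_y$. A vector is \emph{$A$-bounded} if its entries are polynomials in $A$ of degree less than $L_y$ in each $y\in A$. Their coefficients may be rational functions of the other indeterminates.

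\begin{lemma}\label{lem:count}
Let $\mathbb E$ be a field over which the elements of $A$ are indeterminates, and let $W\subseteq\mathbb E(A)^\nu$ be an $\mathbb E(A)$-subspace. The $A$-bounded vectors in $W$ form an $\mathbb E$-space of dimension at most
\[
(L_A-1)\dim W+\dim_{\mathbb E}(W\cap\mathbb E^\nu)\;\le\;L_A\dim W .
\]
\end{lemma}

\begin{proof}
Order the $L_A$ permitted monomials lexicographically. For a monomial $\mathfrak m$, consider the $A$-bounded vectors in $W$ that contain no larger monomial, and let $C_{\mathfrak m}\subseteq\mathbb E^\nu$ be the space of their coefficients at $\mathfrak m$. The dimension in question equals $\sum_{\mathfrak m}\dim C_{\mathfrak m}$, and $C_1=W\cap\mathbb E^\nu$.

It remains to show that $\dim C_{\mathfrak m}\le\dim W$. Take $e$ such vectors whose coefficients at $\mathfrak m$ are linearly independent. Some $e\times e$ minor of these vectors then has a nonzero coefficient at $\mathfrak m^e$. So they are linearly independent over $\mathbb E(A)$.
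\end{proof}

For an $\F(Y)$-subspace $\Lambda\subseteq\F(Y)^\mu$ and $S\subseteq Y$, let $V_S(\Lambda)$ be the set of $S$-bounded vectors in $\Lambda$. It is a vector space over $\F(Y\setminus S)$. We normalize its dimension by setting
\[
h_S(\Lambda)=\frac{\dim V_S(\Lambda)}{L_S}.
\]
In particular, $h_\emptyset(\Lambda)=\dim\Lambda$. The next lemma finds a subspace, defined with few indeterminates, that accounts for almost all of $h_Y(\Lambda)$. Its bound depends on neither $|Y|$ nor $\mu$.

\begin{lemma}[Structure Lemma]\label{lem:junta}
Let $\Lambda\subseteq\F(Y)^\mu$ have dimension at most $\rho$, and let $\eta>0$. There are a set $S\subseteq Y$ with $|S|\le\rho^2L^\rho/\eta$ and a subspace $\Lambda'\subseteq\Lambda$ with a basis in $\F(S)^\mu$ such that $h_Y(\Lambda)-h_Y(\Lambda')\le\eta$.
\end{lemma}

\begin{proof}
For $A\subseteq Y$, let $\Lambda^A$ be the $\F(Y)$-span of $\Lambda\cap\F(Y\setminus A)^\mu$. This is the largest subspace of $\Lambda$ that has a basis not involving $A$. We claim that for disjoint $S,A\subseteq Y$,
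\begin{align}
h_{S\cup A}(\Lambda)&\le h_S(\Lambda)-\frac{h_S(\Lambda)-h_S(\Lambda^A)}{L_A},\label{eq:drop}\\
h_{S\cup A}(\Lambda^A)&\ge h_S(\Lambda^A).\label{eq:keep}
\end{align}

Let $\mathbb E=\F(Y\setminus(S\cup A))$. By listing the coefficients of the monomials in $S$, identify the $S$-bounded vectors with $\mathbb E(A)^\nu$, where $\nu=\mu L_S$. Let $W=V_S(\Lambda)$ and $W_0=W\cap\mathbb E^\nu$. The vectors in $W_0$ do not involve $A$, so $W_0\subseteq V_S(\Lambda^A)$.

Conversely, $\Lambda^A$ is the solution space of linear equations with coefficients in $\F[Y\setminus A]$. Comparing coefficients of the monomials in $S$ turns them into equations over $\mathbb E$ that define $V_S(\Lambda^A)$. Hence $V_S(\Lambda^A)$ has a basis in $W_0$, and $\dim_{\mathbb E}W_0=\dim V_S(\Lambda^A)$.

Now $V_{S\cup A}(\Lambda)$ is the set of $A$-bounded vectors in $W$, so Lemma~\ref{lem:count} gives~\eqref{eq:drop}. Multiplying a basis of $W_0$ by each of the $L_A$ permitted monomials in $A$ gives $\mathbb E$-independent vectors in $V_{S\cup A}(\Lambda^A)$. This proves~\eqref{eq:keep}.

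We construct $S$ in rounds, starting from $S=\emptyset$. In each round, let $\Lambda'=\Lambda^{Y\setminus S}$. If $h_S(\Lambda)-h_S(\Lambda')\le\eta$, we stop. In that case, \eqref{eq:drop} and~\eqref{eq:keep} with $A=Y\setminus S$ give
\[
h_Y(\Lambda)-h_Y(\Lambda')\le h_S(\Lambda)-h_S(\Lambda')\le\eta .
\]

Otherwise, we find a set $A\subseteq Y\setminus S$ with $|A|\le\rho$ and $\Lambda^A=\Lambda'$. Recall that a subspace has a basis over a subfield if and only if its reduced row echelon basis has entries in that subfield. Start with $A=\emptyset$. While the reduced row echelon basis of $\Lambda^A$ involves some $y\in Y\setminus S$, add $y$ to $A$. Each step strictly shrinks $\Lambda^A$, so there are at most $\rho$ steps. At the end, $\Lambda^A$ has a basis in $\F(S)^\mu$ and contains $\Lambda'$, so it equals $\Lambda'$.

Replace $S$ by $S\cup A$. By~\eqref{eq:drop}, this decreases $h_S(\Lambda)$ by more than $\eta L^{-\rho}$. Since $0\le h_S(\Lambda)\le\rho$, there are at most $\rho L^\rho/\eta$ such rounds, and each adds at most $\rho$ indeterminates.
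\end{proof}

\subsection{The Reduction}

Let $T$, $r$ and the graphs $G_\tau$ be as in Appendix~\ref{app:clique}. Fix a prime $q$ with $T<q\le2T$, and set
\[
\rho=3T^2,\qquad\eta=\frac1{4T^2},\qquad J=\frac{\rho^2(T+1)^\rho}{\eta},\qquad\mu=q^{\rho(T+1)^J},\qquad r'=\mu r .
\]
None of these depends on $k$. Since $q>T$, distinct labels stay distinct when their coefficients are reduced modulo $q$. For the new tests, we regard a label as a column vector in $\F_q[Y]^{mT}$. The \emph{rank} of a set of vertices is the dimension of the span of their labels over $\F_q(Y)$.

\paragraph*{Small Sets}
For a color $\alpha$, use the degree bounds $L_y=T+1$ for $y\in\{y_{\alpha,1},\dots,y_{\alpha,T}\}$ and $L_y=T$ for all other $y$. Then $L_Y=(1+1/T)^Tw<3w$. Let $\mathcal D_\alpha\subseteq\F_q[Y]$ be the finite space of polynomials that obey these bounds. It contains all entries of labels of color $\alpha$.

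Consider a subspace $\Lambda\subseteq\F_q(Y)^\mu$ of dimension at most $\rho$ that is spanned by vectors in $\mathcal D_\alpha^\mu$. There are constantly many such pairs $(\alpha,\Lambda)$. For each pair, fix $S$ and $\Lambda'$ as in Lemma~\ref{lem:junta}, so that $|S|\le J$. If $\Lambda'\ne\Lambda$, also fix a vector $\psi\in\F_q[Y]^\mu$ that is orthogonal to $\Lambda'$ but not to $\Lambda$, and put
\[
\Omega_{\alpha,\Lambda}=\{\ip v\psi: v\in\Lambda\cap\mathcal D_\alpha^\mu\}.
\]
This is the image of $V_Y(\Lambda)$ under an $\F_q$-linear map that vanishes on $V_Y(\Lambda')$. So it has at most $q^{\eta L_Y}\le q^{3\eta w}$ elements. Using $q\le(T+1)^2$ and~\eqref{eq:ell}, we get
\begin{equation}\label{eq:omega}
|\Omega_{\alpha,\Lambda}|^{mT}\le2^{3\eta\ell}=2^{3\ell/(4T^2)}.
\end{equation}

\paragraph*{An Evaluation Point}
Take all nonzero elements of the sets $\Omega_{\alpha,\Lambda}$, and all nonzero determinants of $\rho\times\rho$ matrices with entries in $\bigcup_\alpha\mathcal D_\alpha$. These are finitely many nonzero polynomials, independent of $n$. Over a sufficiently large extension field $\F_Q$ of $\F_q$, there is a point at which none of them vanishes. Let $\ev\colon\F_q[Y]\to\F_Q$ be evaluation at this point, applied entrywise to vectors and matrices.

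The field size $Q$ is a constant. Set $c=\lceil\ell/(T^2\log Q)\rceil$, so that
\begin{equation}\label{eq:c}
2^{\ell/T^2}\le Q^c\le Q\cdot2^{\ell/T^2}.
\end{equation}

\paragraph*{The Graphs}
Sample $H\in\F_Q^{c\times mT}$ and $B_1,\dots,B_c\in\F_Q^{mT\times mT}$ uniformly and independently. A \emph{fingerprint} is a tuple $\Gamma=(\Gamma_0,\dots,\Gamma_c)$ with $\Gamma_0\in\F_Q^{c\times T}$ and $\Gamma_1,\dots,\Gamma_c\in\F_Q^{T\times T}$. By~\eqref{eq:c}, there are at most $Q^{2cT^2}=O(2^{2\ell})$ fingerprints. For every target list $\tau$ and every fingerprint $\Gamma$, we output the following subgraph $G_{\tau,\Gamma}$ of $G_\tau$.
\begin{itemize}
\item Keep a vertex $(\alpha,u)$ if $H\ev(u)=\Gamma_0\ev(p_\alpha)$.
\item Keep an edge between kept vertices $(\alpha,u)$ and $(\beta,v)$ if
\begin{equation}\label{eq:edge}
\ev(u)^\top B_j\ev(v)=\ev(p_\alpha)^\top\Gamma_j\ev(p_\beta)\qquad\text{for all }j\in[c],
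\end{equation}
and the same holds with the two vertices exchanged.
\end{itemize}
The number and size of the graphs and the running time are as stated in Theorem~\ref{thm:free}.

\subsection{Analysis}

\begin{lemma}[One Side Has Low Rank]\label{lem:lowrank}
With probability $1-2^{-\Omega(n)}$, every biclique in every $G_{\tau,\Gamma}$ has a side of rank less than $\rho$.
\end{lemma}

\begin{proof}
Fix a fingerprint and two lists of $\rho$ colored labels, each list linearly independent over $\F_q(Y)$. By the choice of $\ev$, their evaluations form matrices $U,V\in\F_Q^{mT\times\rho}$ of full column rank. So the matrices $U^\top B_jV$ are uniform and independent. By~\eqref{eq:c}, condition~\eqref{eq:edge} holds for all $\rho^2$ pairs with probability
\[
Q^{-c\rho^2}\le2^{-\ell\rho^2/T^2}=2^{-3\rho\ell}.
\]
There are $O(2^{2\ell})\cdot(k2^\ell)^{2\rho}$ choices of the fingerprint and the lists. The total failure probability is therefore $O(2^{-(\rho-2)\ell})$.
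\end{proof}

\begin{lemma}[Few Vertices per Color]\label{lem:evasive}
With probability $1-2^{-\Omega(n)}$, the following holds in every $G_{\tau,\Gamma}$: a set of vertices of one color and of rank at most $\rho$ has at most $\mu$ elements.
\end{lemma}

\begin{proof}
A nonzero vector $z\in\Omega_{\alpha,\Lambda}^{mT}$ has $\ev(z)\ne0$, so $H\ev(z)=0$ holds with probability $Q^{-c}$. By~\eqref{eq:omega} and~\eqref{eq:c}, the probability that this happens for some $\alpha$, $\Lambda$ and $z$ is $O(2^{-\ell/(4T^2)})$. Assume that it does not happen.

Suppose that $u_0,\dots,u_\mu$ are the labels of distinct vertices of color $\alpha$ in $G_{\tau,\Gamma}$, and that their rank is at most $\rho$. The differences $z_a=u_a-u_0$, for $a\in[\mu]$, are distinct and nonzero. They have entries in $\mathcal D_\alpha$ and satisfy $H\ev(z_a)=0$.

Let $\Lambda\subseteq\F_q(Y)^\mu$ be the row space of the matrix with columns $z_1,\dots,z_\mu$. It has dimension at most $\rho$ and is spanned by vectors in $\mathcal D_\alpha^\mu$. Let $S$ and $\Lambda'$ be the objects fixed for $(\alpha,\Lambda)$.

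\emph{Case 1: $\Lambda'\ne\Lambda$.} Put $z=\sum_a\psi_az_a$. Each entry of $z$ is the inner product of a row with $\psi$, so $z\in\Omega_{\alpha,\Lambda}^{mT}$. The rows span $\Lambda$, which is not orthogonal to $\psi$, so $z\ne0$. But $H\ev(z)=\sum_a\ev(\psi_a)H\ev(z_a)=0$, contrary to our assumption.

\emph{Case 2: $\Lambda'=\Lambda$.} The reduced row echelon basis of $\Lambda$ has entries in $\F_q(S)$. Hence every column $z_a$ is an $\F_q(S)$-linear combination of the at most $\rho$ pivot columns. Rewrite each column as the list of its coefficients with respect to the monomials in $Y\setminus S$. This rewriting is injective and $\F_q(S)$-linear. So the columns become $S$-bounded vectors in an $\F_q(S)$-space of dimension at most $\rho$.

By Lemma~\ref{lem:count}, there are at most $q^{\rho L_S}\le\mu$ such vectors, including the zero vector. This is impossible, since the $\mu$ columns are distinct and nonzero.
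\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
\emph{Completeness.} Let $x\in\{0,1\}^n$ be a root of $P$. Its shares form a $k$-clique in some $G_\tau$. Stack $X_1,\dots,X_m$ into one matrix and reduce modulo $q$ to obtain $X\in\F_q[Y]^{mT\times T}$. The share of color $\alpha$ is then $Xp_\alpha$. For the fingerprint
\[
\Gamma_0=H\ev(X),\qquad\Gamma_j=\ev(X)^\top B_j\ev(X)\quad(j\in[c]),
\]
all vertices and edges of this clique are kept.

\emph{Soundness.} For large $n$, the conclusions of Lemmas~\ref{lem:lowrank} and~\ref{lem:evasive} both hold with probability at least $9/10$. Assume that they do, and that some $G_{\tau,\Gamma}$ contains $K_{r',r'}$. One side has rank less than $\rho$, so it contains each color at most $\mu$ times. Since $r'=\mu r$, this side contains $r$ vertices $(\alpha,u_\alpha)$ of distinct colors.

Let $(\beta,v)$ and $(\beta,v')$ be vertices of the same color on the other side. Both labels agree with every $u_\alpha$. Over $\K$, this gives
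\[
\ip{v_i}{p_\alpha}=\ip{u_{\alpha,i}}{p_\beta}=\ip{v'_i}{p_\alpha}\qquad\text{for all }i\in[m]
\]
and for $r\ge T$ colors $\alpha$. These vectors $p_\alpha$ span $\K^T$, so $v=v'$. Hence the other side has pairwise distinct colors.

No color occurs on both sides, because adjacent vertices have different colors. Thus $G_\tau$ contains a colorful $K_{r,r}$, which has minimum degree $r$. By the soundness of Theorem~\ref{thm:colorful}, $P$ has a root in $\{0,1\}^n$.
\end{proof}

\end{document}
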